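\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\C{\mathcal C}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\ep{\varepsilon}
\def\en{\mathbb N}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
\renewcommand\qedsymbol{$\blacksquare$}

\begin{document}

\title[Complemented subspaces of separable $\C(K)$ spaces]
{Complemented subspaces of separable $\C(K)$ spaces: reflexive subspaces and complexity of isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complemented subspace of $\C[0,1]$ which has separable dual and contains an infinite-dimensional reflexive subspace. Hence such a space need not be $c_0$-saturated, need not embed into $\C(K)$ with $K$ scattered, and need not be isomorphic to an $L_1$-predual. We also realize every analytic quasi-order as the embeddability relation on a family of complemented subspaces of $\C[0,1]$ of Szlenk index at most $\omega^2$. Thus, although the separable $\C(K)$ spaces are classified by the height of $K$, their complemented subspaces are as hard to classify as all separable Banach spaces.
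\end{abstract}

\maketitle

\section{Introduction}

Let us fix the terminology. Banach spaces are real, compact spaces are Hausdorff, $\en=\{1,2,\dots\}$ and $\omega=\{0,1,\dots\}$. The space $\C(K)$ of continuous functions and the space $c_0(E)$ of null sequences in $E$ carry the supremum norm. A Banach space is \emph{$c_0$-saturated} if each of its closed infinite-dimensional subspaces contains a copy of $c_0$. It is an \emph{$L_1$-predual} if its dual is isometric to some $L_1(\mu)$.

The \emph{height} $ht(K)$ of a compact space $K$ is the first ordinal at which its Cantor--Bendixson derivatives become empty. If there is such an ordinal, $K$ is \emph{scattered}; otherwise $ht(K)=\infty$. We write $\Gamma(\alpha)$ for the least ordinal of the form $\omega^\xi$ that is at least $\alpha$, and $\Gamma(\infty)=\infty$. For a weak$^*$ compact set $A\subseteq E^*$, the set $s_\ep(A)$ is obtained by deleting all relatively weak$^*$ open subsets of diameter less than $\ep$. The number of iterations needed to reach the empty set is $Sz(A,\ep)$, and $Sz(A)=\sup_{\ep>0}Sz(A,\ep)$. The \emph{Szlenk index} of $E$ is $Sz(E)=Sz(B_{E^*})$.

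By the theorems of Bessaga and Pe\l czy\'nski \cite{BP} and of Milutin (see \cite{RosSurvey}), $\Gamma(ht(K))$ is a complete isomorphic invariant of $\C(K)$ for infinite compact metric spaces $K$. It equals $Sz(\C(K))$, see \cite{RosSurvey}. Rondo\v s and Somaglia \cite{RS} proved that, for arbitrary infinite compact $K$, it can even be recovered from the space $\C(K,E)$ of vector-valued functions, provided that $E$ does not contain $c_0$. We are concerned with the question of how much of this theory survives when we pass to complemented subspaces.

The complemented subspace problem, which goes back to Pe\l czy\'nski \cite{Pel}, asks whether a complemented subspace of a $\C(K)$ space is isomorphic to a space of the same kind. Plebanek and Salguero-Alarc\'on \cite{PS} found a nonseparable counterexample. The separable case is listed as open in \cite{dHT,DLT,RosSurvey}, and several results point towards a positive answer. Let $X$ be an infinite-dimensional complemented subspace of $\C[0,1]$. If $X^*$ is nonseparable, then $X$ is isomorphic to $\C[0,1]$ by Rosenthal's theorem \cite{Ros}. If $X^*$ is separable, then $X$ is a quotient of $\C(K)$ for a countable compact $K$, as shown by Benyamini \cite{Ben}. Moreover, $X$ is isomorphic to $c_0$ or contains $\C([0,\omega^\omega])$; see \cite[Section 5]{RosSurvey} for an account of these results.

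Much of the later work was aimed at a weaker conjecture, namely that $X$ is $c_0$-saturated whenever $X^*$ is separable; see \cite{Gas1} and the discussion following \cite[Problem 10]{DLT}. Bourgain \cite{Bou} proved that an operator on $\C[0,1]$ which is an isomorphism on an infinite-dimensional subspace of finite cotype fixes a copy of $\C[0,1]$. Gasparis obtained the same conclusion for asymptotic $\ell_1$ subspaces \cite{Gas1}, and for contractions which are isometric on an infinite-dimensional subspace not containing $c_0$ \cite{Gas2}. In particular, if $X^*$ is separable, then $X$ contains no infinite-dimensional superreflexive subspace. Our first result shows that the weaker conjecture is nevertheless false.

\begin{thm}\label{reflexive}
There is a complemented subspace $X$ of $\C[0,1]$ such that $X^*$ is separable and $X$ contains an infinite-dimensional reflexive subspace with an unconditional basis. The space $X$ does not embed into $\C(K)$ for any scattered compact $K$, and it is not isomorphic to any $L_1$-predual.
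\end{thm}

One might still hope to classify the complemented subspaces by some refinement of the height. Our second result rules this out. Recall that a \emph{quasi-order} is a reflexive and transitive relation.

\begin{thm}\label{complex}
Let $R$ be an analytic quasi-order on $\{0,1\}^\en$. There is a bounded, strongly continuous family $(P_a)_{a\in\{0,1\}^\en}$ of projections on $\C[0,1]$ whose ranges $Z_a$ have separable duals and Szlenk index at most $\omega^2$, and such that the following are equivalent for all $a,b$:
\begin{itemize}
\item[(i)] $aRb$;
\item[(ii)] $Z_a$ is isomorphic to a complemented subspace of $Z_b$;
\item[(iii)] $Z_a$ is isomorphic to a subspace of $Z_b$.
\end{itemize}
Moreover, $Z_a$ and $Z_b$ are isomorphic if and only if $aRb$ and $bRa$.
\end{thm}

Let $SB$ be the standard Borel space of closed subspaces of $\C[0,1]$. Ferenczi, Louveau and Rosendal \cite{FLR} proved that isomorphism on $SB$ is a complete analytic equivalence relation, that is, it is analytic and every analytic equivalence relation is Borel reducible to it. The complemented subspaces already carry all of this complexity.

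\begin{cor}\label{cor}
There is a Borel map $E\mapsto Z_E$ of $SB$ into itself such that each $Z_E$ is complemented in $\C[0,1]$, $Sz(Z_E)\le\omega^2$, and $Z_E$ is isomorphic to $Z_F$ exactly when $E$ is isomorphic to $F$. Also, there are continuum many complemented subspaces of $\C[0,1]$ none of which embeds into another.
\end{cor}

The bound $\omega^2$ is the Szlenk index of $\C([0,\omega^\omega])$, so by the dichotomy quoted above it cannot be lowered. Each of the two theorems contains a negative answer to the separable complemented subspace problem.

Both proofs use a compact family $K$ of subsets of a countable set, together with a Markov semigroup which deletes elements at random and makes every set finite at once. The functions which are H\"older continuous along this semigroup, in the little-o sense, form a complemented subspace of $c_0(\C(K))$ with separable dual. The projection is a version of the classical retraction of a sequence space onto a Besov space \cite[Theorem 6.4.3]{BL}.

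For Theorem \ref{reflexive}, $K$ is the norming set of a space of Tsirelson type \cite{Tsi}, built from sums of rapidly growing averages as in \cite{AM}. Its weights are chosen to compensate for the deletions. For Theorem \ref{complex}, $K$ consists of depth-first traversals of a binary tree. This choice was suggested by Preiss's theorem that the rationals are not a Prokhorov space \cite{Pre} and by Alspach's quotient of $\C([0,\omega^\omega])$ \cite{Als}. The coding by trees follows \cite{FLR,LR}. The transfinite averaging in Proposition \ref{main} is a branching form of the argument of \cite{BP} and \cite[Proposition 2.4]{RS}.

Proofs end with $\blacksquare$, and the proof of a claim inside another proof ends with $\square$.

\section{The proofs}

We first describe the construction shared by the two theorems. Let $\Lambda$ be a countable set, whose subsets we identify with points of $\{0,1\}^\Lambda$. Let $\Omega$ be a countable set of \emph{clocks}, and suppose that a finite set $\Omega(\gamma)\subseteq\Omega$ is given for each $\gamma\in\Lambda$. For $x\subseteq\Lambda$ and $N\subseteq\Omega$ put
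\[x[N]=\{\gamma\in x:\Omega(\gamma)\cap N=\emptyset\}.\]
A nonempty closed set $K\subseteq\{0,1\}^\Lambda$ is a \emph{thinning space} if $x[N]\in K$ for all $x\in K$ and $N\subseteq\Omega$. Let $(\tau_c)_{c\in\Omega}$ be independent exponential random variables with mean $1$. For $t\ge0$, $x\in K$ and $f\in\C(K)$ set
\[x^t=x[\{c:\tau_c\le t\}],\qquad T_tf(x)=\mathbb E f(x^t).\]
We call $K$ \emph{mortal} if $x^t$ is almost surely finite for each $x\in K$ and $t>0$.

If $f$ depends on finitely many coordinates, then so does $T_tf$, and only finitely many clocks are involved. Hence $(T_tf-f)/t$ converges uniformly, as $t\to0$, to
\[Lf(x)=\sum_{c\in\Omega}\big(f(x[\{c\}])-f(x)\big).\]
Such functions are dense in $\C(K)$, and the exponential law has no memory. Thus $(T_t)$ is a strongly continuous semigroup of contractions on $\C(K)$, and $\norm{T_tf-f}\le t\norm{Lf}$ for $f$ as above. Put $J_{-1}=0$ and, for $k\ge0$,
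\[J_kf=4^k\int_0^{4^{-k}}T_tf\,dt,\qquad \Delta_k=J_k-J_{k-1}.\]
The space we are interested in is
\[X_K=\{f\in\C(K):\lim_k2^k\norm{\Delta_kf}=0\},\qquad \norm f_X=\sup_{k\ge0}2^k\norm{\Delta_kf}.\]

\begin{lemma}\label{space}
Let $K$ be a thinning space.
\begin{itemize}
\item[(a)] If $\norm f\le M$ and $\norm{T_tf-f}\le Mt$ for all $t$, then $f\in X_K$ and $\norm f_X\le2M$. Each $J_k$ maps $\C(K)$ boundedly into $X_K$.
\item[(b)] We have $\norm f\le4\norm f_X$ on $X_K$. Both $X_K$ and $c_0(X_K)$ are isomorphic to complemented subspaces of $\C[0,1]$.
\item[(c)] If $K$ is mortal, then $X_K^*$ is separable.
\item[(d)] Let $\Lambda'\subseteq\Lambda$ satisfy $x\cap\Lambda'\in K$ for all $x\in K$, and let $K'=\{x\in K:x\subseteq\Lambda'\}$. Then $Qf(x)=f(x\cap\Lambda')$ is a contractive projection on $X_K$ whose range is isometric to $X_{K'}$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\norm{T_tf-f}\le Mt$ for all $t$, then $\norm{J_mf-f}\le\frac12M4^{-m}$, and so
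\begin{equation}\label{jackson}
\norm{\Delta_mf}\le\tfrac52M4^{-m},\qquad m\ge1.
\end{equation}
The semigroup law also gives $\norm{T_tJ_k-J_k}\le2\cdot4^kt$. These two estimates prove (a).

For (b), define $U\colon X_K\to c_0(\C(K))$ and $V\colon c_0(\C(K))\to\C(K)$ by
\[Uf=(2^k\Delta_kf)_{k\ge0},\qquad V\big((f_k)_{k\ge0}\big)=\sum_{k\ge0}2^{-k}(J_k+J_{k-1})f_k.\]
The $J_k$ are commuting contractions which tend strongly to the identity. Therefore
\[VUf=\sum_{k\ge0}(J_k^2-J_{k-1}^2)f=f,\]
and $\norm f\le4\norm f_X$ because $\norm V\le4$. Next,
\[2^{m-k}\norm{\Delta_m(J_k+J_{k-1})}\le7\cdot2^{-\abs{m-k}}.\]
This is trivial for $m\le k$, and for $m>k$ it follows from \eqref{jackson} with $M=\frac524^k$. Hence $V$ maps $c_0(\C(K))$ boundedly into $X_K$, and $UV$ is a projection onto the isometric copy $U(X_K)$ of $X_K$. Finally, $c_0(c_0(\C(K)))$ is isometric to $c_0(\C(K))$, which is complemented in $\C([0,\omega]\times K\times[0,1])$. The last space is isomorphic to $\C[0,1]$ by Milutin's theorem.

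For (c), let $D$ be the countable set of finite members of $K$. By mortality,
\[J_kf(x)=\sum_{y\in D}p_y(x)f(y),\qquad p_y(x)=4^k\int_0^{4^{-k}}\mathbb P(x^t=y)\,dt,\]
where the $p_y$ are nonnegative Borel functions with sum $1$. Thus $J_k^*$ takes values in $\ell_1(D)$. By the Hahn--Banach theorem, each element of $X_K^*$ is the sum of a norm convergent series of functionals $f\mapsto\int2^k\Delta_kf\,d\mu_k$, where the $\mu_k$ are measures on $K$. It follows that the evaluations at points of $D$ span a dense subspace of $X_K^*$.

In (d) we have $(x\cap\Lambda')^t=x^t\cap\Lambda'$. So the restriction $\C(K)\to\C(K')$ and its right inverse $f\mapsto f(\,\cdot\cap\Lambda')$ are contractions which intertwine the operators $\Delta_k$, and the assertion follows.
\end{proof}

We now define the thinning space used for Theorem \ref{reflexive}. For sequences, $u\preceq v$ means that $u$ is an initial segment of $v$, and $u\prec v$ that it is a proper one. Put $q(m)=2^{2^m}-1$. Let $\Lambda_1$ consist of all nonempty finite initial segments of integer sequences $(n_1,m_1,i_1,n_2,m_2,i_2,\dots)$ such that
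\[0<\abs{n_1}<m_1<\abs{n_2}<m_2<\cdots,\qquad1\le i_j\le q(m_j).\]
A segment ending with $n_j$ is a \emph{sum node}; it has label $\abs{n_j}$ and sign $\sgn n_j$. A segment ending with $m_j$ is a \emph{mean node} with label $m_j$. A segment ending with $i_j$ is a \emph{slot} and has no label. We write $\lab u$ for the label of a node $u$. Only finitely many nodes have a given label.

Let $K_1$ be the family of all $x\subseteq\Lambda_1$ with the following properties.
\begin{itemize}
\item[(K1)] The set $x$ contains the nonempty initial segments of its elements.
\item[(K2)] It has at most one element of length $1$, its \emph{root}. A slot has at most one immediate successor in $x$, and a sum node with label $n$ has at most $n$.
\item[(K3)] There are no nodes $u,v,w\in x$ such that $u\preceq w$, the nodes $u$ and $v$ are incomparable, and $\lab u\le\lab v\le\lab w$.
\end{itemize}
The last condition says that subtrees starting at incomparable nodes use successive intervals of labels. In particular, no label occurs twice in $x$. The clocks are the slots, and $\Omega(\gamma)$ is the set of slots $c\preceq\gamma$. All three conditions are closed and are preserved by $x\mapsto x[N]$, so $K_1$ is a thinning space.

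Put $\beta_m(0)=0$ and $\beta_m(q)=2^{-m}q^{-1}\log_2(1+q)$ for $1\le q\le q(m)$. For such $q$,
\begin{equation}\label{beta}
\begin{gathered}
\beta_m(q)\le\tfrac12,\qquad q\beta_m(q)\le q(m)\beta_m(q(m))=1,\\
0\le q\beta_m(q)-(q-1)\beta_m(q-1)\le2^{1-m}/q.
\end{gathered}
\end{equation}
If $u\in x$ is a mean node, let $\deg_xu$ be the number of its immediate successors in $x$; we call them the slots of $u$. For $v\in x$, let $c_x(v)$ be the product of the numbers $\beta_{\lab u}(\deg_xu)$ over all mean nodes $u\prec v$. Define $e_n(x)=\sgn(v)c_x(v)$ if $x$ has a sum node $v$ with label $n$, and $e_n(x)=0$ otherwise. Each $e_n$ depends on finitely many coordinates. Let $Y$ be the closed linear span of $(e_n)$ in $\C(K_1)$.

If $c\in x$ is a slot, then $x_c=\{\gamma\in\Lambda_1:c^\frown\gamma\in x\}$ belongs to $K_1$. For a finite sum $f=\sum a_ne_n$ and for $x$ with root $v$, the definitions give
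\begin{equation}\label{rec}
f(x)=\sgn(v)a_{\lab v}+\sum_u\beta_{\lab u}(\deg_xu)\sum_cf(x_c),
\end{equation}
where $u$ runs over the immediate successors of $v$ in $x$, and $c$ over the slots of $u$.

\begin{lemma}\label{inside}
The space $K_1$ is mortal, and $\norm{T_tf-f}\le t\norm f$ for all $f\in Y$ and $t\ge0$.
\end{lemma}

\begin{proof}
Let $x\in K_1$ be infinite. By (K2) and K\"onig's lemma it has an infinite branch. Let $c$ be a slot on this branch and $u$ the next node. The nodes above $u$ have unbounded labels. Hence, by (K3), every node of $x$ which does not extend $c$ has label less than $\lab u$, and $x[\{c\}]$ is finite. The branch has infinitely many slots, so for $t>0$ one of them almost surely satisfies $\tau_c\le t$. Thus $K_1$ is mortal.

For the second assertion it suffices to show that $\norm{Lf}\le\norm f$ for finite sums $f=\sum a_ne_n$. Fix $x\in K_1$. Slots outside $x$ contribute nothing to $Lf(x)$. Let $u\in x$ be a mean node with label $m$ and slots $c_1,\dots,c_q$, where $q\ge1$, and put $z_l=f(x_{c_l})$. Then
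\[f(x[\{c_j\}])-f(x)=c_x(u)\Big(\beta_m(q-1)\sum_{l\ne j}z_l-\beta_m(q)\sum_lz_l\Big).\]
Summing over $j$ we obtain
\[c_x(u)\big((q-1)\beta_m(q-1)-q\beta_m(q)\big)\sum_lz_l,\]
which has modulus at most $2^{1-m}\norm f$ by \eqref{beta}. The mean nodes of $x$ have distinct labels, all at least $2$. Therefore $\abs{Lf(x)}\le\norm f$.
\end{proof}

\begin{lemma}\label{noc0}
The sequence $(e_n)$ is a normalized unconditional basis of $Y$, and $Y$ contains no copy of $c_0$.
\end{lemma}

\begin{proof}
We have $\abs{e_n}\le1=e_n(\{(n)\})$. Reversing the signs of all sum nodes with label $n$ gives a bijection of $K_1$ which turns $e_n$ into $-e_n$ and fixes the other $e_i$. So $(e_n)$ is $1$-unconditional. Reversing all signs shows that $\norm f=\sup f$ for $f\in Y$.

\smallskip
\emph{Claim. Let $1\le N<N'$ and $f=\sum_{N<n\le N'}a_ne_n$. Then $f(x)\ge\norm f/4$ for some $x\in K_1$ all of whose labels lie in $[N,N']$.}

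\begin{proof}[Proof of Claim]\renewcommand\qedsymbol{$\square$}
Let $M\ge0$ be the supremum of $f(x)$ over those $x$ whose labels are all at least $N$. Deleting the nodes with labels greater than $N'$, and everything above them, does not change $f(x)$. Hence $M$ is attained at one of the finitely many $x$ with labels in $[N,N']$.

Now let $x\in K_1$ have a root with label less than $N$, and consider \eqref{rec}. The first term vanishes. There are fewer than $N$ nodes $u$ with $\lab u>N$. With their subtrees they can be attached to a new root with label $N$, so together they contribute at most $M$. Among the remaining nodes $u$, by (K3) only the one with the largest label can have a label greater than $N$ above it. The others contribute $0$.

For this one node, the slots $c$ such that $x_c$ has no label less than $N$ contribute at most $M$ in total, by \eqref{beta}. By (K3) again, at most one of the other slots satisfies $f(x_c)\ne0$, and it contributes at most $\norm f/2$. We conclude that $\norm f\le2M+\norm f/2$.
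\end{proof}

If $Y$ contained $c_0$, some normalized block sequence $(f_j)$ of $(e_n)$ would have uniformly bounded finite subsums. Passing to a subsequence and using the Claim, we get successive intervals $I_1<I_2<\cdots$ and $x_j\in K_1$ such that $f_j(x_j)\ge1/4$ and $I_j$ contains both the support of $f_j$ and the labels of $x_j$.

Fix $n$, and start with the root $(n)$. Attach to it a mean node with label $m_1>n$ and with all its $q(m_1)$ slots. Into these slots insert distinct trees $x_j$ with $\min I_j>m_1$. Then attach a mean node whose label $m_2$ lies beyond all the intervals used so far, and fill its $q(m_2)$ slots in the same way. Continue until the root has $n$ successors. The resulting set $x$ belongs to $K_1$. If $f$ is the sum of the blocks which were used, then $f(x)\ge n/4$ by \eqref{beta} and \eqref{rec}. As $n$ is arbitrary, this is a contradiction.
\end{proof}

Next we define the thinning space used for Theorem \ref{complex}. A \emph{word} is a finite sequence of zeros and ones. Words are ordered lexicographically, each word preceding its proper extensions. Enumerate the nonempty words as $u_1,u_2,\dots$, and put
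\[d_j=2^{2^j},\qquad\kappa_j=2^{d_{j+1}}+\sum_{i<j}2^{d_i}\ell_i,\qquad\ell_j=j\kappa_j.\]
A \emph{position of type $j$} is a pair $(w,l)$, where $w$ is a word of length $d_j$ and $1\le l\le\ell_j$. Positions are ordered lexicographically too. The \emph{cone} of a word $v$ is the set of positions $(w,l)$ with $v\preceq w$. It is an order interval.

Let $\mathcal U=\bigcup_{n\ge0}\{0,1\}^n\times\omega^n$, ordered by extension in both coordinates. We write its elements as $s=(s',s'')$. Let $\Lambda_2$ be the set of pairs $(s,p)$ such that $s\in\mathcal U$ and $p$ is a position of some type $j$ with $u_j\preceq s'$. We call $s$ the \emph{label} of $(s,p)$. Only finitely many elements have a given label. Order $\Lambda_2$ by
\[(s_1,p_1)<(s_2,p_2)\iff s_1\prec s_2\text{ and }p_1<p_2,\]
and let $K_2$ be the family of all chains in $\Lambda_2$. Each chain is finite or has order type $\omega$. The clocks are the nonempty words, and $\Omega(s,(w,l))$ is the set of nonempty initial segments of $w$. Then $K_2$ is a thinning space. If the positions of a chain $y$ all lie in the cone of one word of length $D$, then its elements have $D$ clocks in common, and hence
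\begin{equation}\label{cone}
\mathbb P(y^t\ne\emptyset)\le e^{-tD}.
\end{equation}

\begin{lemma}\label{szlenk}
The space $K_2$ is mortal, and $Sz(c_0(X_{K_2}))\le\omega^2$.
\end{lemma}

\begin{proof}
Given $D\in\en$, divide the positions into finitely many classes: the cones of the words of length $D$, and one singleton for each remaining position. The classes are intervals. So all but finitely many elements of an infinite chain $x$ have their positions in one cone. By \eqref{cone}, $x^t$ is infinite with probability at most $e^{-tD}$. Since $D$ is arbitrary, $K_2$ is mortal.

Fix $k\ge0$ and $\ep>0$. Define a weak$^*$ continuous map $\phi_k\colon K_2\to X_{K_2}^*$ by $\phi_k(x)(f)=2^k\Delta_kf(x)$. Let $H_n$ be the closed set of chains which meet at most $n$ classes, and let $x$ meet exactly $n\ge1$ classes. Let $(s,p)$ be the first element of $x$ in the last of these classes, and let $x_0$ be the initial part of $x$ ending with $(s,p)$. The chains which agree with $x$ on all elements with labels $\preceq s$ form a neighbourhood of $x$. If $y\in H_n$ lies in this neighbourhood, then $y\supseteq x_0$, and $y\setminus x_0$ is empty or has its positions in one cone. Thus $\mathbb P(y^t\ne x_0^t)\le e^{-tD}$. Integrating in $t$, we get $\norm{\phi_k(y)-\phi_k(x_0)}\le C_k/D$, where $C_k$ depends only on $k$.

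Choose $D$ with $2C_k/D<\ep/3$. A point of $s_\ep(\phi_k(H_n))$ is the weak$^*$ limit of a sequence $\phi_k(x_i)$, $x_i\in H_n$, which stays at distance at least $\ep/3$ from it. We may assume that $x_i\to x$, and the preceding estimate forces $x\in H_{n-1}$. Hence $s_\ep(\phi_k(H_n))\subseteq\phi_k(H_{n-1})$. Since $H_0$ is a singleton and $H_n=K_2$ for large $n$, the index $Sz(\phi_k(K_2),\ep)$ is finite.

Let $A\subseteq c_0(X_{K_2})^*$ consist of $0$ and of the copies of all the sets $\pm\phi_k(K_2)$ in all coordinates. It is weak$^*$ compact, and its weak$^*$ closed convex hull is the dual ball. Each nonzero point has a neighbourhood meeting only finitely many of these copies. So the $\omega$-th $\ep$-derivative of $A$ is contained in $\{0\}$, and $Sz(A)\le\omega+1$. It remains to use the fact that the inequality $Sz(A)\le\omega^2$ passes to the weak$^*$ closed convex hull, see \cite{Cau,LPR}.
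\end{proof}

From now on, a \emph{tree} is a nonempty set $\cT\subseteq\mathcal U$ closed under initial segments. Let $\pi[\cT]\subseteq\{0,1\}^\en$ be the set of first coordinates of its infinite branches. Let $\Lambda_\cT$ consist of the elements of $\Lambda_2$ with labels in $\cT$, let $K_\cT$ be the space of chains in $\Lambda_\cT$, and put $X_\cT=X_{K_\cT}$. The next proposition is the main step towards Theorem \ref{complex}.

\begin{prop}\label{main}
Let $\cS$ and $\cT$ be trees with $\pi[\cS]\not\subseteq\pi[\cT]$. Then $X_\cS$ is not isomorphic to a subspace of $c_0(X_\cT)$.
\end{prop}

\begin{proof}
Let $\iota\colon X_\cS\to c_0(X_\cT)$ be a bounded operator, and let $\iota_r$, $r\in\en$, be its coordinates. Enumerate $\en\times\omega$ as $(r(i),k(i))$, $i\in\en$, and define operators from $\C(K_\cS)$ to $\C(K_\cT)$ by
\[B_i=2^{k(i)}\iota_{r(i)}J_1,\qquad A_i=\Delta_{k(i)}B_i.\]
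Then $\sup_i\norm{A_ig}=\norm{\iota J_1g}$ and $\lim_i\norm{A_ig}=0$ for every $g$. In particular, $C=\sup_i\norm{A_i}$ is finite. Fix $\eta>0$. We will find $g\in\C(K_\cS)$ such that
\begin{equation}\label{goal}
\norm{J_1g}\ge\tfrac89\quad\text{and}\quad\sup_i\norm{A_ig}\le2\eta.
\end{equation}
Since $\eta$ is arbitrary, Lemma \ref{space}(b) then shows that $\iota$ is not an embedding.

\smallskip
\emph{The functions.} Fix $a\in\pi[\cS]\setminus\pi[\cT]$ and an infinite branch of $\cS$ with first coordinate $a$. A position of type $j$ is \emph{admissible} if $u_j\prec a$. We build a finite sequence, one term at a time. The $m$-th term consists of an admissible position $p_m=(w_m,l_m)$, a weight $\lambda_m>0$, a label $s_m$ on the fixed branch and an integer $n_m$. We require that $0=n_0<n_1<\cdots$, and that the pairs $\gamma_m=(s_m,p_m)$ form an increasing sequence in $\Lambda_\cS$. Let $\chi_m$ be the indicator of $\{x\in K_\cS:\gamma_m\in x\}$, and put
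\[\varphi_m=\sum_{m'\le m,\ w_{m'}\preceq w_m}\lambda_{m'}\chi_{m'},\qquad F_m=\max\{0,\varphi_1,\dots,\varphi_m\},\qquad g_m=F_m-F_{m-1}.\]
The function $\varphi_m-\lambda_m\chi_m$ is either $0$ or an earlier $\varphi_{m'}$. Hence
\begin{equation}\label{incr}
0\le g_m\le\lambda_m\chi_m.
\end{equation}

Let $\cT_n$ be the finite tree of those $s\in\cT$ whose length and whose entries in $s''$ are at most $n$. We call $\cT_{n_m}\setminus\cT_{n_{m-1}}$ the $m$-th \emph{block}, and put $\eta_m=2^{-m}\eta$. Given the earlier terms, an admissible $p_m$ beyond the earlier positions, and $\lambda_m$, we can choose $s_m$ and $n_m$ so that
\begin{itemize}
\item[(H1)] $\norm{A_ig_m}\le\eta_m$ for $i>n_m$;
\item[(H2)] $\abs{B_ig_m(y)}\le\eta_m/2$ if $i\le n_{m-1}$ and $y\in K_\cT$ has no label in the $m$-th block.
\end{itemize}
Indeed, a chain has at most one element with position $p_m$. So, as $s_m$ runs along the branch, the candidates for $g_m$ are disjointly supported by \eqref{incr}, and they tend weakly to $0$. Choose $s_m$ so that $\abs{B_ig_m(y)}\le\eta_m/4$ for $i\le n_{m-1}$ and for the finitely many $y$ with labels in $\cT_{n_{m-1}}$. Then choose $n_m$ so large that (H1) holds and that, for these $i$, replacing any $y$ by $y\cap\Lambda_{\cT_{n_m}}$ changes $B_ig_m(y)$ by at most $\eta_m/4$. In what follows, $s_m$ and $n_m$ are always chosen in this way. To append a term we thus only name its position and its weight.

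\smallskip
\emph{The ranks.} The nodes $s\in\cT$ with $s'\prec a$ form a tree without infinite branches. Hence there is an ordinal-valued function $\rho$ on $\cT$ such that $\rho(s)>0$ exactly when $s'\prec a$, and $\rho(\tilde s)<\rho(s)$ whenever $s\prec\tilde s$ and $\rho(s)>0$.

Consider triples $z=(i,c,y)$, where $i\in\en$, $c$ is a maximal chain of $\cT$, and $y\in K_\cT$ has all its labels in $c$. Every pair $(i,y)$ occurs in some triple. Write $Ag(z)=A_ig(y)$. Put $\rho_m(z)=\rho(\emptyset)+1$ if $i>n_m$. Otherwise let $\rho_m(z)$ be the value of $\rho$ at the last node of $c\cap\cT_{n_m}$. Each $\rho_m$ takes finitely many values, and $\rho_m\le\rho_{m-1}$. Moreover,
\begin{equation}\label{rank}
\rho_m(z)=\rho_{m-1}(z)>0\quad\Longrightarrow\quad\abs{Ag_m(z)}\le\eta_m.
\end{equation}
For $i>n_m$ this is (H1). In the other case, the hypothesis implies that $i\le n_{m-1}$ and that $c$ misses the $m$-th block. Then (H2) applies to all subsets of $y$, and \eqref{rank} follows from the definition of $\Delta_{k(i)}$.

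\smallskip
\emph{The layers.} Different parts of the sequence will have to be interleaved, and we describe this by a game. A word is \emph{open} if none of the words $w_m$ used so far is lexicographically greater than it. The game starts from a sequence of some length $m_0$, an open word $v$ and a number $\lambda>0$. We append terms whose words properly extend $v$. From time to time we declare an open word $e\succ v$ to be an \emph{exit}. Immediately after each declaration, an opponent may append finitely many terms whose words properly extend $e$. We must stop after finitely many moves. The set $\sigma$ of indices of our own terms must then satisfy:
\begin{itemize}
\item[(L1)] every infinite binary sequence extending $v$ extends exactly one exit;
\item[(L2)] for each $m\in\sigma$ there is an exit $e$ with $w_m\preceq e$;
\item[(L3)] $\sum\{\lambda_m:m\in\sigma,\ w_m\preceq e\}=\lambda$ for each exit $e$.
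\end{itemize}
We call $\sigma$ a \emph{layer} with \emph{root} $v$ and \emph{width} $\lambda$.

Suppose that $\sigma_1,\dots,\sigma_q$ are layers of width $\lambda$ in the same sequence, and that their roots $v_1,\dots,v_q$ are all proper initial segments of a word $w_\mu$. Then
\begin{equation}\label{width}
0\le\sum\{g_m:m\ge\mu,\ m\in\sigma_1\cup\dots\cup\sigma_q\}\le\lambda.
\end{equation}
To see this, put $\psi_v=\sum_{w_m\preceq v}\lambda_m\chi_m$ for a word $v$, and let $v_*$ be the longest of the roots. The function $\psi_{v_*}$ is $0$ or equals $\varphi_m$ for some $m<\mu$, so $\psi_{v_*}\le F_{\mu-1}$. Let $m\in\sigma_l$. A term $m'\le m$ with $v_l\prec w_{m'}\preceq w_m$ was appended during the game which produced $\sigma_l$, since $v_l$ was open at its start. By (L1) and (L2) it was not appended by the opponent. Hence (L3) gives $\varphi_m\le\psi_{v_l}+\lambda\le\psi_{v_*}+\lambda$. Now fix $x\in K_\cS$. The intervals $(F_{m-1}(x),F_m(x)]$ are disjoint, and each nonempty one ends at $\varphi_m(x)$. For the indices in \eqref{width} they therefore lie in $[\psi_{v_*}(x),\psi_{v_*}(x)+\lambda]$, which proves \eqref{width}.

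\smallskip
\emph{Claim. Let $\xi$ be an ordinal and $\ep>0$. For any starting sequence of length $m_0$, any open word $v$ and any $\lambda>0$, we have a strategy which produces, against every opponent, a layer $\sigma$ with root $v$ and width $\lambda$ such that}
\begin{equation}\label{claim}
\Big|\sum_{m\in\sigma}Ag_m(z)\Big|\le\ep+\sum_{m\in\sigma}\eta_m\qquad\text{whenever }\rho_{m_0}(z)\le\xi.
\end{equation}

\begin{proof}[Proof of Claim]\renewcommand\qedsymbol{$\square$}
We use induction on $\xi$. First let $\xi=0$, and let $M$ bound $\norm{B_i}$ for $i\le n_{m_0}$. Since $d_{j+1}=d_j^2$, the functions
\[\theta_j(t)=\min\{1,\ j^{-1}+2^{d_j}e^{-td_{j+1}}\}\]
tend to $0$ at each $t>0$. By dominated convergence we can choose $j$ such that $u_j\prec a$, $\abs{u_j}\ge n_{m_0}$, $d_j>\abs v$, and
\[M\lambda\,4^k\int_0^{4^{-k}}\theta_j(t)\,dt\le\frac\ep2\qquad\text{whenever }0\le k\le k(i)\text{ for some }i\le n_{m_0}.\]
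We go through the words $e\succ v$ of length $d_j$ in lexicographic order. For each of them we append the positions $(e,1),\dots,(e,\ell_j)$, all with weight $\lambda/\ell_j$, and declare $e$ an exit. This produces a layer $\sigma$ with at most $2^{d_j}\ell_j$ elements. By \eqref{width}, the function $h=\sum_{m\in\sigma}g_m$ has norm at most $\lambda$.

Let $z=(i,c,y)$ satisfy $\rho_{m_0}(z)=0$. Then $i\le n_{m_0}$, and $c$ contains a node of length at most $n_{m_0}$ whose first coordinate is not an initial segment of $a$. Consequently no $s\in c$ satisfies $u_j\preceq s'$, and $y$ has no position of type $j$. Mark the elements of $y$ of type less than $j$. For each word of length $d_{j+1}$, mark also the first element of $y$ in its cone, if there is one. At most $\kappa_j$ elements are marked.

The elements of $y$ with labels in a given block form an interval of $y$. If this interval has no marked element, then it lies in one of these cones. By \eqref{cone}, the expected number of $m\in\sigma$ such that $y^t$ has a label in the $m$-th block is therefore at most $\kappa_j+2^{d_j}\ell_je^{-td_{j+1}}$. For these $m$ we use $\norm{B_ig_m}\le M\lambda/\ell_j$, and for the others we use (H2). Together with $\norm{B_ih}\le M\lambda$, this yields
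\[\abs{T_tB_ih(y)}\le M\lambda\theta_j(t)+\frac12\sum_{m\in\sigma}\eta_m.\]
Averaging in $t$, we obtain \eqref{claim}.

Now let $\xi>0$, and choose $N\in\en$ with $C\lambda/N\le\ep/2$. We stack $N$ generations of sublayers of width $\lambda/N$, as follows. Start a sublayer of the first generation with root $v$. Whenever a sublayer of a generation less than $N$ declares an exit $e$, interrupt it and build a sublayer of the next generation with root $e$. The exits of generation $N$ are our exits, and there the real opponent moves. Suppose that the $q$-th sublayer to be started begins when the sequence has length $m$. For it we use the inductive hypothesis with $2^{-q-1}\ep$ and with the largest value of $\rho_m$ which is less than $\xi$ (with $0$ if there is no such value).

By downward induction on the generation, each interruption at $e$ adds finitely many terms, all with words properly extending $e$. It is thus a legal move of the opponent in the interrupted game. So all the games end, and the union $\sigma$ of the sublayers is a layer with root $v$ and width $\lambda$.

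Let $\rho_{m_0}(z)\le\xi$. Let $\mu\ge m_0$ be the first index with $\rho_\mu(z)<\xi$, and put $\mu=\infty$ if there is none. We split $\sigma$ into three parts. For $m\in\sigma$ with $m<\mu$ we have $\abs{Ag_m(z)}\le\eta_m$ by \eqref{rank}. The sublayers started when the sequence had length at least $\mu$ are covered by the inductive hypothesis. Together they contribute at most $\ep/2$ plus the sum of their $\eta_m$. The remaining indices are at least $\mu$, and they belong to sublayers whose games were in progress when the $\mu$-th term was appended. The roots of these sublayers are proper initial segments of $w_\mu$. By \eqref{width}, this last part contributes at most $C\lambda/N\le\ep/2$. This proves \eqref{claim}.
\end{proof}

Apply the Claim to the empty sequence and the empty word, with $\lambda=1$, $\ep=\eta$, $\xi=\rho(\emptyset)+1$ and an opponent who does nothing. Let $m$ be the length of the resulting sequence, and put $g=F_m=g_1+\dots+g_m\ge0$. By \eqref{claim}, $\norm{A_ig}\le2\eta$ for all $i$.

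Let $x=\{\gamma_1,\dots,\gamma_m\}$ and $t\le1/4$. The words all of whose nonempty initial segments $c$ satisfy $\tau_c>t$ form a Galton--Watson tree, in which each of the two children is kept with probability $p=e^{-t}\ge3/4$. This tree is finite with probability $((1-p)/p)^2\le1/9$. If it is infinite, it contains an exit $e$ by (L1), and then $g(x^t)\ge\psi_e(x^t)=1$ by (L3). Thus $J_1g(x)\ge8/9$, and \eqref{goal} holds.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{reflexive}]
By Lemmas \ref{space} and \ref{inside}, the space $X_{K_1}$ has separable dual, is isomorphic to a complemented subspace $X$ of $\C[0,1]$, and contains $Y$, with $\frac14\norm f\le\norm f_X\le2\norm f$ for $f\in Y$. In particular, $Y$ does not contain $\ell_1$. A space with an unconditional basis which contains neither $c_0$ nor $\ell_1$ is reflexive, by James's theorem \cite[Theorem 1.c.12]{LT}. So $Y$ is reflexive by Lemma \ref{noc0}.

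If $K$ is scattered, each separable subspace of $\C(K)$ lies in a subalgebra isometric to $\C(K')$ with $K'$ countable. An infinite-dimensional $L_1$-predual with separable dual has dual isometric to $\ell_1$. Hence, if one of the remaining assertions failed, a space with dual isometric to $\ell_1$ would contain a subspace $Y'$ isomorphic to $Y$. Extreme functionals on a subspace extend to extreme functionals, so the dual ball of $Y'$ would have only countably many extreme points. This is impossible for the ball of an infinite-dimensional reflexive space, by the theorem of Lindenstrauss and Phelps \cite{LP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
By \cite[Theorem 2.4]{LR}, there is a set $\mathcal N\subseteq\bigcup_n\{0,1\}^n\times\{0,1\}^n\times\omega^n$, closed under initial segments, with the following two properties. First, $aRb$ if and only if there is $\zeta\in\omega^\en$ with $(a|n,b|n,\zeta|n)\in\mathcal N$ for all $n$. Second, if $(u,v,r)$ and $(v,w,r')$ belong to $\mathcal N$, then so does $(u,w,r+r')$, the sum being coordinatewise. Consider the trees
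\[\cT^b=\bigcup_{n\ge0}\{(u,r)\in\{0,1\}^n\times\omega^n:(u,b|n,r)\in\mathcal N\}.\]
Then $\pi[\cT^b]=\{a:aRb\}$.

Let $Q_bf(x)=f(x\cap\Lambda_{\cT^b})$. The map $b\mapsto Q_bf$ is locally constant if $f$ depends on finitely many coordinates, so it is continuous for each $f\in\C(K_2)$. The $Q_b$ commute with the $\Delta_k$. Acting coordinatewise, they therefore form a strongly continuous family of contractive projections on $c_0(X_{K_2})$. By Lemma \ref{space}(d), the range of $Q_b$ is isometric to $c_0(X_{\cT^b})$. By Lemma \ref{space}(b) there are operators $U\colon c_0(X_{K_2})\to\C[0,1]$ and $V\colon\C[0,1]\to c_0(X_{K_2})$ such that $VU$ is the identity. Put $P_b=UQ_bV$. Its range $Z_b$ is isomorphic to $c_0(X_{\cT^b})$. By Lemmas \ref{space}(c) and \ref{szlenk}, $Z_b^*$ is separable and $Sz(Z_b)\le\omega^2$.

Suppose that $aRb$, and let $\zeta$ witness this. The map which sends a node $(u,r)$ of length $n$ to $(u,r+\zeta|n)$ is an order isomorphism of $\cT^a$ onto a tree $\cS\subseteq\cT^b$. It preserves first coordinates, so it induces an order isomorphism of $\Lambda_{\cT^a}$ onto $\Lambda_\cS$ which preserves the clocks. Hence $X_{\cT^a}$ is isometric to $X_\cS$, and Lemma \ref{space}(d) gives (ii). The implication from (ii) to (iii) is trivial. If $aRb$ fails, then $a\in\pi[\cT^a]\setminus\pi[\cT^b]$, and (iii) fails by Proposition \ref{main}.

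Finally, each $Z_a$ is isomorphic to its square. If $aRb$ and $bRa$, then each of $Z_a$, $Z_b$ is isomorphic to a complemented subspace of the other, and Pe\l czy\'nski's decomposition gives $Z_a\simeq Z_a\oplus Z_b\simeq Z_b$. The converse follows from (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Identify $SB$ with $\{0,1\}^\en$ by a Borel isomorphism, and apply Theorem \ref{complex} to the relation of isomorphism, which is analytic (see \cite{FLR}). If $O\subseteq\C[0,1]$ is open, then
\[\{a:Z_a\cap O\ne\emptyset\}=\bigcup_{f\in\C[0,1]}\{a:P_af\in O\}\]
is open, so $a\mapsto Z_a$ is Borel. For the last assertion, apply the theorem to the relation of equality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Als} D.~E. Alspach, \emph{A quotient of $C(\omega^\omega)$ which is not isomorphic to a subspace of $C(\alpha)$, $\alpha<\omega_1$}, Israel J. Math. 35 (1980), 49--60.

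\bibitem{AM} S.~A. Argyros and P.~Motakis, \emph{A reflexive hereditarily indecomposable space with the hereditary invariant subspace property}, Proc. London Math. Soc. 108 (2014), 1381--1416.

\bibitem{Ben} Y.~Benyamini, \emph{An extension theorem for separable Banach spaces}, Israel J. Math. 29 (1978), 24--30.

\bibitem{BL} J.~Bergh and J.~L\"ofstr\"om, \emph{Interpolation Spaces. An Introduction}, Springer, 1976.

\bibitem{BP} C.~Bessaga and A.~Pe\l czy\'nski, \emph{Spaces of continuous functions (IV)}, Studia Math. 19 (1960), 53--62.

\bibitem{Bou} J.~Bourgain, \emph{A result on operators on $C[0,1]$}, J. Operator Theory 3 (1980), 275--289.

\bibitem{Cau} R.~M. Causey, \emph{The Szlenk index of injective tensor products and convex hulls}, J. Funct. Anal. 272 (2017), 3375--3409.

\bibitem{dHT} D.~de Hevia and P.~Tradacete, \emph{Complemented subspaces of Banach lattices}, arXiv:2505.24084.

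\bibitem{DLT} P.~Dodos, J.~Lopez-Abad and S.~Todorcevic, \emph{Banach spaces and Ramsey theory: some open problems}, arXiv:1006.2668.

\bibitem{FLR} V.~Ferenczi, A.~Louveau and C.~Rosendal, \emph{The complexity of classifying separable Banach spaces up to isomorphism}, J. London Math. Soc. 79 (2009), 323--345.

\bibitem{Gas1} I.~Gasparis, \emph{Operators on $C[0,1]$ preserving copies of asymptotic $\ell_1$ spaces}, Math. Ann. 333 (2005), 831--858.

\bibitem{Gas2} I.~Gasparis, \emph{On a problem of H.~P. Rosenthal concerning operators on $C[0,1]$}, Adv. Math. 218 (2008), 1512--1525.

\bibitem{LPR} G.~Lancien, A.~Proch\'azka and M.~Raja, \emph{Szlenk indices of convex hulls}, J. Funct. Anal. 272 (2017), 498--521.

\bibitem{LP} J.~Lindenstrauss and R.~R. Phelps, \emph{Extreme point properties of convex bodies in reflexive Banach spaces}, Israel J. Math. 6 (1968), 39--48.

\bibitem{LT} J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach Spaces I}, Springer, 1977.

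\bibitem{LR} A.~Louveau and C.~Rosendal, \emph{Complete analytic equivalence relations}, Trans. Amer. Math. Soc. 357 (2005), 4839--4866.

\bibitem{Pel} A.~Pe\l czy\'nski, \emph{Projections in certain Banach spaces}, Studia Math. 19 (1960), 209--228.

\bibitem{PS} G.~Plebanek and A.~Salguero-Alarc\'on, \emph{The complemented subspace problem for $C(K)$-spaces: a counterexample}, Adv. Math. 426 (2023), 109103.

\bibitem{Pre} D.~Preiss, \emph{Metric spaces in which Prohorov's theorem is not valid}, Z. Wahrscheinlichkeitstheorie verw. Gebiete 27 (1973), 109--116.

\bibitem{RS} J.~Rondo\v s and J.~Somaglia, \emph{Isomorphisms of $\C(K,E)$ spaces and height of $K$}, arXiv preprint, June 2022.

\bibitem{Ros} H.~P. Rosenthal, \emph{On factors of $C([0,1])$ with non-separable dual}, Israel J. Math. 13 (1972), 361--378; correction, ibid. 21 (1975), 93--94.

\bibitem{RosSurvey} H.~P. Rosenthal, \emph{The Banach spaces $C(K)$}, in Handbook of the Geometry of Banach Spaces, Vol.~2, North-Holland, 2003, 1547--1602.

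\bibitem{Tsi} B.~S. Tsirelson, \emph{Not every Banach space contains an imbedding of $\ell_p$ or $c_0$}, Funct. Anal. Appl. 8 (1974), 138--141.

\end{thebibliography}

\end{document}
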